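\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newenvironment{Proofc}[1]{\smallskip\par\noindent\textsc{#1}\quad}{\hfill$\Box$\bigskip\par}
\newenvironment{Remc}[1]{\smallskip\par\noindent\textsc{#1}\quad}{\smallskip\par}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\Sym}{\mathbb S}
\newcommand{\bz}{\mathbf z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}
\title{Failure of continuous dependence for the ergodic problem of uniformly elliptic equations with a counterexample to stochastic homogenization}
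\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that homogenization can fail for uniformly elliptic equations $u^\e+H(x,x/\e,D^2u^\e,\omega)=0$, where $H$ is Lipschitz continuous in the slow and in the fast variable, and stationary ergodic in the fast one. In every dimension $n\geq 64$ we construct such an operator for which, almost surely, $u^\e(x)$ has no limit as $\e\to0^+$ at any point $x$. The medium can be quasi-periodic, with frequencies $1$ and $\sqrt2$. It can also be mixing, with a finite range of dependence on each bounded set of Hessians.

The cause lies in the ergodic problem. We show that the ergodic constant of a periodic nonconvex operator obeys no continuous dependence estimate, with any modulus, that is independent of the period.
\end{abstract}

\begin{description}
\item[{\bf MSC 2020}:] 35B27, 35B30, 35J60, 35R60, 49L25.
\item[{\bf Keywords}:] Continuous dependence estimates, ergodic problems, stochastic homogenization, almost periodic homogenization, nonconvex elliptic equations, viscosity solutions.
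\end{description}

\section{Introduction}

We address two linked questions on fully nonlinear uniformly elliptic operators: how the ergodic constant depends on the operator, and whether equations with a slow and a fast variable homogenize beyond the periodic setting.

\vskip2mm

Given an operator $H(y,X)$ periodic in $y$, the {\it ergodic problem} asks for a constant $U$ and a periodic viscosity solution $v$ of
\begin{equation}\label{erg}
H(y,D^2v)=U\qquad\text{in }\R^n.
\end{equation}
A {\it continuous dependence estimate} bounds the change of $U$, or of $v$, by the change of the operator. Estimates for $U$ are due to Evans~\cite{Ev}, to Alvarez and Bardi~\cite{AB} for Bellman operators and to Marchi~\cite{M12} for Bellman--Isaacs operators. Marchi~\cite{M14} then proved a Lipschitz estimate for $v$ in the Bellman case, and used it to obtain a rate of convergence in periodic homogenization. We refer to~\cite{CM,KL,ST} for other results on rates in periodic media.

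These estimates are needed even for qualitative homogenization. Consider
\begin{equation}\label{hom}
u^\e+H\left(x,\frac x\e,D^2u^\e,\omega\right)=0\qquad\text{in }\R^n,
\end{equation}
where $\omega$ is the realization of the medium. The effective operator $\overline H(x,X)$ is the ergodic constant of $H(x,\cdot,X+\cdot)$, and the perturbed test function method identifies the limit points of $u^\e$ as solutions of
\begin{equation}\label{eff}
u+\overline H(x,D^2u)=0\qquad\text{in }\R^n.
\end{equation}
The convergence of the whole family is then deduced from uniqueness for~\eqref{eff}. The uniqueness theorems for nonconvex operators require some regularity in $x$ (see~\cite{IL} and the account in~\cite{Kr}). In periodic media this regularity is supplied by a continuous dependence estimate.

\vskip2mm

For stationary ergodic media, the linear theory goes back to Papanicolaou and Varadhan~\cite{PV} and the fully nonlinear one to Caffarelli, Souganidis and Wang~\cite{CSW}. See also Armstrong and Smart~\cite{AS1}, Lions and Souganidis~\cite{LS} for almost periodic media, and~\cite{CS,AS2} for rates under mixing assumptions. When $H$ does not depend on $x$, uniform ellipticity and ergodicity suffice for homogenization, and convexity plays no role. When it does, uniqueness for~\eqref{eff} is again needed, and the periodic estimates are not available. To our knowledge, it was not known whether~\eqref{hom} always homogenizes for a nonconvex Lipschitz operator.

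We show that it does not. Our two results hold in every dimension $n\geq64$.
\begin{itemize}
\item Two periodic operators with fixed ellipticity and Lipschitz constants can be arbitrarily close, while their ergodic constants differ by at least $1$ (Theorem~\ref{thm:cde}). Thus no continuous dependence estimate is uniform in the period.
\item There is a uniformly elliptic, Lipschitz, stationary ergodic operator such that almost surely, for every $x$,
\[
\liminf_{\e\to0^+}u^\e(x)\leq-1,\qquad \limsup_{\e\to0^+}u^\e(x)\geq 1
\]
(Theorem~\ref{thm:hom}). The medium may be quasi-periodic. It may also be generated by Poisson processes, with a finite range of dependence on each bounded set of Hessians.
\end{itemize}
Counterexamples to stochastic homogenization were found for nonconvex Hamilton--Jacobi equations by Ziliotto~\cite{Zi} and by Feldman and Souganidis~\cite{FS}. There the cell problem itself fails to average. This cannot happen here: by~\cite{CSW}, our operator homogenizes as soon as the slow variable is frozen at any point.

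\vskip2mm

Let us describe the construction. Near the origin of $\R^4$, consider
\begin{equation}\label{vpm}
v^\pm_\infty(x)=\frac{x_1^2+x_2^2-x_3^2-x_4^2}{|x|^{7/4}}\mp|x|^{1/2}.
\end{equation}
We want these functions to act as a strict subsolution and a strict supersolution of the effective operator, although their difference has a maximum. This forces $\overline H(\cdot,X)$ to vary by an amount of order $|X|$ over arbitrarily short distances. To produce this from a Lipschitz operator, we build periodic correctors which act as {\it amplifiers}. Such a corrector has a huge indefinite Hessian in a small core of each cell. There, a small relative change of the operator creates a mode $|z|^{1/2}$, which has order one in the rest of the cell. The main difficulty is to join amplifiers of unbounded strength without losing uniform ellipticity. Finally, we place the amplifiers at widely separated scales. For suitable $\e$, the first amplifier which has not yet averaged decides whether $u^\e$ is large or small.

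Several ingredients come from earlier work. Homogeneous solutions of degree less than one for linear equations with measurable coefficients were found by Safonov~\cite{Sa}, and the analogue of degree one of the first term in~\eqref{vpm} appears in~\cite{HNY}. Nadirashvili~\cite{Na} discovered the instability of nondivergence equations with rough coefficients. The method of prescribing Hessians with indefinite differences, and then defining the operator by an infimum, is that of Nadirashvili and Vl\u adu\c t~\cite{NV1,NV2}. Alternating scales are used with the Borel--Cantelli lemma in~\cite{Zi}.

Our examples have limits. The length scale of the medium grows with $|X|$, so they do not cover a range of dependence which is uniform in $X$, as assumed in~\cite{AS2}. Written in Isaacs form, the operators have unbounded running costs. We have not tried to minimize the dimension.

\vskip2mm

Section~\ref{sect:cde} deals with the ergodic problem and contains the construction of the operator. Section~\ref{sect:hom} gives the counterexample to homogenization.

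\vskip4mm

\textbf{Notations: } $\Sym^n$ is the space of symmetric $n\times n$ matrices with the operator norm $|X|$. We denote by $\mu(X)$ the positive part of the largest eigenvalue of $X$. Thus $\mu(X+Y)\leq\mu(X)+|Y|$, and for a block diagonal matrix both $|X|$ and $\mu(X)$ are maxima over the blocks. An inequality containing $\mu(\pm X)$ is asserted for both signs. We write $\N=\{1,2,\dots\}$ and $\T^m=\R^m/\Z^m$. The distance on $\T^m$ is $|z-z'|$, and points near $0$ are identified with points of $\R^m$. The symbols $\wedge$ and $\vee$ mean minimum and maximum. The letters $c$, $C$ denote positive constants which depend only on $n$ and may change from line to line.

\section{Failure of continuous dependence for the ergodic problem}\label{sect:cde}

We consider problem~\eqref{erg} under the following assumptions:
\begin{itemize}
\item[(A1)] $H$ is $P\Z^n$-periodic in $y$ for some $P>0$;
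\item[(A2)] $\nu\tr Y\leq H(y,X)-H(y,X+Y)\leq\nu^{-1}\tr Y$ whenever $Y\geq0$, with $\nu>0$;
\item[(A3)] $|H(y,0)|\leq K$ and $|H(y,X)-H(y',X)|\leq L(1+|X|)|y-y'|$.
\end{itemize}
There is then exactly one ergodic constant $U$ (see~\cite{Ev,IL}). Testing~\eqref{erg} at the extrema of $v-W$, we get
\begin{equation}\label{minmax}
\min_y H(y,D^2W(y))\leq U\leq\max_y H(y,D^2W(y))
\end{equation}
for every smooth periodic function $W$.

From now on $n\geq64$. We split the first $64$ coordinates of $y\in\R^n$ into sixteen blocks of four, called $y^0$ and $y^{g,l}$, with $g\in\Z/3\Z$ and $l=1,\dots,5$. For $i\in\N$, $y^{i,l}$ means $y^{g,l}$ with $g\equiv i\pmod 3$. A {\it phase} is a family $\bz=(z_{i,l})$ of points of $\T^4$, indexed by $i\in\N$ and $l=1,\dots,5$.

Both of our theorems follow from the next Proposition, whose proof occupies the last part of this Section.

\begin{Proposition}\label{prop}
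There exist constants $\Lambda>1$ and $r_*\in(0,1/4)$, functions $v_k^\pm:\T^4\to[-2,2]$ for $k\in\N\cup\{\infty\}$, functions $w_{i,l}\in C^\infty(\T^4\times\T^4)$ and an operator $F(x,\bz,X)$, with $x\in\T^4$ and $X\in\Sym^n$, having the properties below. We set $\Gamma_i:=1+\max_l\|w_{i,l}\|_{C^3}$, and we denote by $N_k^\pm(x,\bz)\in\Sym^n$ the block diagonal matrix equal to
\begin{equation}\label{N}
D^2v^\pm_k(x)\ \text{ in block }0,\qquad
\sum_{i\leq k,\ i\equiv g}D_z^2w_{i,l}(x,z_{i,l})\ \text{ in block }(g,l),
\end{equation}
and to zero elsewhere.
\begin{itemize}
\item[(i)] For finite $k$, $v_k^\pm$ is smooth. The function $v_\infty^\pm$ is smooth outside $0$ and is given by~\eqref{vpm} near $0$. For $x\neq0$, only finitely many $w_{i,l}(x,\cdot)$ are nonzero.
\item[(ii)] $|F(x,\bz,0)|\leq C$, and $\tr Y\leq F(x,\bz,X+Y)-F(x,\bz,X)\leq\Lambda\tr Y$ for $Y\geq0$.
\item[(iii)] For $X$ in a bounded set, $F$ depends on only finitely many $z_{i,l}$. Moreover,
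\[
|F(x,\bz,X)-F(\tilde x,\tilde\bz,X)|\leq C(1+|X|)\Big(|x-\tilde x|+\sum_{i,l}\Gamma_i|z_{i,l}-\tilde z_{i,l}|\Big).
\]
\item[(iv)] If $k\in\N$ and $\max_l|z_{k+1,l}|\leq r_*/2$, then for every $x$
\[
F(x,\bz,N_k^+(x,\bz))\geq1\ \text{ if $k$ is even},\qquad
F(x,\bz,N_k^-(x,\bz))\leq0\ \text{ if $k$ is odd}.
\]
For $k=\infty$, both inequalities hold for every $\bz$ and every $x\neq0$.
\end{itemize}
\end{Proposition}

Here is our result on the ergodic problem.

\begin{Theorem}\label{thm:cde}
Let $n\geq64$. There are constants $\nu$, $K$, $L$ with the following property. For every $\delta>0$ there exist two operators $H_1$, $H_2$, satisfying (A1)--(A3) with these constants and with a common period, such that
\[
|H_1(y,X)-H_2(y,X)|\leq\delta(1+|X|)\qquad\forall (y,X)\in\R^n\times\Sym^n,
\]
while their ergodic constants satisfy $U_2-U_1\geq1$.
\end{Theorem}

\begin{Proofc}{Proof of Theorem~\ref{thm:cde}}
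For small $r>0$, set $x_1=(r,0,0,0)$, $x_2=(0,0,r,0)$ and $R=r^{-7/4}$. At these two points the Hessian of the first term of~\eqref{vpm} equals, respectively,
\[
R\diag\left(-\tfrac3{16},\tfrac14,-\tfrac{15}4,-\tfrac{15}4\right)\qquad\text{and}\qquad
R\diag\left(\tfrac{15}4,\tfrac{15}4,\tfrac3{16},-\tfrac14\right).
\]
The Hessian of the second term is $O(r^{-3/2})$. Hence, for small $r$,
\begin{equation}\label{order}
D^2v_\infty^-(x_2)-D^2v_\infty^+(x_1)\geq RI.
\end{equation}
Take $k$ such that $w_{i,l}(x_1,\cdot)=w_{i,l}(x_2,\cdot)=0$ for $i>k$, and let $P=\sum_{i\leq k}\Gamma_i$. Put $z_{i,l}(y)=y^{i,l}/P$ for $i\leq k$ and $z_{i,l}(y)=0$ for $i>k$. With $M=\diag(D^2v^+_\infty(x_1),0)\in\Sym^n$, define for $j=1,2$
\[
H_j(y,X)=-R^{-1}F(x_j,\bz(y),M+RX),\qquad W_j(y)=R^{-1}P^2\sum_{i,l}w_{i,l}(x_j,z_{i,l}(y)).
\]
Since $|M|\leq CR$, Proposition~\ref{prop}-$(ii)$ and -$(iii)$ give (A1)--(A3) with constants independent of $r$. They also give $|H_1-H_2|\leq Cr(1+|X|)$.

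We have $M+RD^2W_1=N_\infty^+(x_1,\bz(y))$. By~\eqref{order}, $M+RD^2W_2$ is obtained from $N_\infty^-(x_2,\bz(y))$ by subtracting a nonnegative matrix of trace at least $4R$. Therefore Proposition~\ref{prop}-$(iv)$ and -$(ii)$ yield $H_1(y,D^2W_1)\leq0$ and $H_2(y,D^2W_2)\geq4$. By~\eqref{minmax}, $U_1\leq0$ and $U_2\geq4$. It remains to take $r$ small.
\end{Proofc}

The proof of Proposition~\ref{prop} needs three lemmas. The first describes some elementary functions, the second a single amplifier, and the third the whole family of matrices~\eqref{N}.

\vskip2mm

Fix an even $1$-periodic function $\varsigma$, equal to $|t|$ for $|t|\leq1/4$, smooth and concave on $(0,1)$, with $\varsigma''(1/2)<0$. For $z\in\T^4$ let
\[
r(z)=\Big(\sum_{i=1}^4\varsigma(z_i)^2\Big)^{1/2},\qquad
q(z)=\varsigma(z_1)^2+\varsigma(z_2)^2-\varsigma(z_3)^2-\varsigma(z_4)^2 .
\]
Then $r^2$ and $q$ are smooth, $|q|\leq r^2\leq1$, and $r(z)=|z|$ if either side is less than $1/4$. Fix also a smooth convex function $\varrho\geq1/2$ on $[0,\infty)$, constant near $0$, with $\varrho(t)=t$ for $t\geq1$. Set $\rho_d=d\varrho(r/d)$ for $0<d<1/4$, and $\rho_0=r$. Thus $r\vee\frac d2\leq\rho_d\leq r\vee d$. For $s\in[0,1]$ define
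\[
f_s(\rho)=\rho^{-1}(s+\rho)^{-3/4},\qquad \varphi_{s,d}=q\,f_s(\rho_d),\qquad\psi_d=\rho_d^{1/2}.
\]

\begin{Lemma}\label{l:elem}
Let $s\in[0,1]$, $d\in[0,1/4)$ and $z\in\T^4$, with $\rho:=\rho_d(z)>0$. At the point $z$ the following holds.
\begin{itemize}
\item[(i)] $|D^2\varphi_{s,d}|\leq Cf_s(\rho)$ and $|D^2\psi_d|\leq C\rho^{-3/2}$. Also, $|D^3\varphi_{0,d}|+|D^3\psi_d|\leq C\rho^{-11/4}$.
\item[(ii)] If $r<1/4$, there are unit vectors $e_+$, $e_-$, depending only on $z$, such that
$\pm D^2\varphi_{s,d}(e_\pm,e_\pm)\geq f_s(\rho)/4$.
If also $r\geq d$, then, with $e_0=z/r$,
\begin{gather*}
D^2\psi_d(e_\pm,e_\pm)=\tfrac12r^{-3/2},\qquad D^2\psi_d(e_0,e_0)=-\tfrac14r^{-3/2},\\
|D^2\varphi_{s,d}(e_0,e_0)|\leq\frac{2r}{s+r}f_s(r).
\end{gather*}
\item[(iii)] If $r\geq d$, then $\mu(-D^2\psi_d)\geq cr^{-3/2}$.
\end{itemize}
\end{Lemma}

\begin{Proofc}{Proof of Lemma~\ref{l:elem}}
Point $(i)$ follows from the bounds $|D^j\rho_d|\leq C\rho^{1-j}$, $|D^jq|\leq C\rho^{2-j}$ and $|f_s^{(j)}(\rho)|\leq C\rho^{-j}f_s(\rho)$, for $j\leq3$.

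For $(ii)$, choose $e_+\in\R^2\times\{0\}$ and $e_-\in\{0\}\times\R^2$ orthogonal to $z$. Along the line $z+te_\pm$, the functions $q$ and $r^2$ change by $\pm t^2$ and $t^2$. Since $0\leq\varrho'\leq1$,
\[
|D^2\varphi_{s,d}(e_\pm,e_\pm)\mp2f_s(\rho)|\leq r|f_s'(\rho)|\leq\tfrac74f_s(\rho).
\]
For $r\geq d$ we have $\psi_d=|z|^{1/2}$, which gives the two identities. In the same region, along a ray, $\varphi_{s,d}$ is $r(s+r)^{-3/4}$ times a constant in $[-1,1]$. Its second derivative is therefore at most $\frac32(s+r)^{-7/4}$ in absolute value.

Point $(iii)$ follows from $(ii)$ when $r<1/4$. On the compact set $\{r\geq1/4\}$ we have $\psi_d=r^{1/2}$, and it suffices to find at each point a direction with negative second derivative. If some $z_i=1/2$, the $i$-th coordinate direction works. Otherwise, let $e$ have components $\varsigma(z_i)/\varsigma'(z_i)$, understood as $0$ if $z_i=0$. By concavity, $r(z+te)\leq(1+t)r(z)$ for small $|t|$, with equality at $t=0$. Hence $D^2\psi_d(e,e)\leq-\frac14r^{1/2}$.
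\end{Proofc}

By Lemma~\ref{l:elem}, there is a constant $C_0\geq1$ such that both functions $v=\varphi_{0,d}\mp\psi_d$ satisfy
\begin{equation}\label{macro}
|v|\leq2,\qquad |D^2v|\leq C_0(r\vee d)^{-7/4},\qquad\mu(\pm D^2v)\geq\tfrac18(r\vee d)^{-7/4}-C_0 .
\end{equation}
We fix $\Theta=(16C_0)^4$ and set $\tau(\xi)=\log_\Theta|\xi|$ for $\xi\in\R^4\setminus\{0\}$. We also fix two smooth functions $\beta,\theta:\R\to[0,1]$. The function $\beta$ is supported in $(-\frac14,\frac14)$ and equals $1$ on $[-\frac18,\frac18]$. The function $\theta$ is supported in $(-\frac34,\frac34)$ and equals $1$ on $[-\frac58,\frac58]$.

Let $J\subset\N$ be a finite arithmetic progression of step $2$, let $a\in\R^4$ be a unit vector, and let $0<d<1/4$. The corresponding {\it amplifier} is the smooth function
\begin{equation}\label{chi}
\chi(\xi,z)=\int_{-\infty}^{\tau(\xi)}b(u)\varphi_{s(u),d}(z)\,du+t(\xi)\psi_d(z),
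\end{equation}
where
\[
b(u)=\sum_{j\in J}\Theta^j\beta(u-j+1),\quad s(u)=\dist(u,\Z)^8,\quad
t(\xi)=(a\cdot\xi)\sum_{j\in J}\theta(\tau(\xi)-j).
\]
When $|\tau(\xi)-j|\leq3/4$ with $j\in J$, the integral is constant in $\xi$ and only the second term moves. Between these intervals, $t$ vanishes and the integral grows. The variation of $s(u)$ makes the two regimes compatible, as point $(ii)$ below shows.

\begin{Lemma}\label{l:amp}
There is $r_*\in(0,1/4)$ such that the following holds for all $J$, $a$ and $d\leq r_*$, with constants independent of them. Given $\xi$, $\xi'$ and $z$, set
\[
B=D_z^2\chi(\xi,z),\qquad B'=D_z^2\chi(\xi',z),\qquad \cR=d^{1/8}|t(\xi)-t(\xi')|\,(|B|+|B'|).
\]
\begin{itemize}
\item[(i)] $|B|\leq C(\mu(\pm B)+|\xi|)$. If $|z|\leq r_*$, then $|B|\leq C\mu(\pm B)$, and
\[
\Theta^j\rho_d(z)^{-13/8}\leq8\mu(\pm B)\qquad\text{for all $j\in J$ with $j\leq\tau(\xi)+3/4$.}
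\]
\item[(ii)] $|B-B'|\leq C\left(\mu(B-B')+|\xi-\xi'|+\cR\right)$.
\item[(iii)] If $\tau(\xi)$ and $\tau(\xi')$ lie in $[j-\frac58,j+\frac58]$ for some $j\in J$, then
\[a\cdot(\xi'-\xi)\leq C(\mu(B-B')+\cR).\]
\end{itemize}
\end{Lemma}

\begin{Proofc}{Proof of Lemma~\ref{l:amp}}
Write $r=r(z)$ and $\rho=\rho_d(z)$. For an interval $I$, put
\[
A_I=\int_Ib(u)D^2\varphi_{s(u),d}(z)\,du,\qquad W_I=\int_Ib(u)f_{s(u)}(\rho)\,du .
\]
The matrices $\pm B$ and $B-B'$ all have the form $S=\pm A_I+tD^2\psi_d(z)$, with $t\in\R$. By Lemma~\ref{l:elem}, $|S|\leq C(W_I+|t|\rho^{-3/2})$. Testing $S$ on $e_\pm$, we find an absolute constant $c_1>0$ such that
\begin{equation}\label{dom}
r<\tfrac14,\quad|t|\rho^{-3/2}\leq c_1W_I\quad\Longrightarrow\quad \mu(S)\geq W_I/8\geq c|S|.
\end{equation}
We shall impose finitely many smallness conditions on $r_*$, involving only $c_1$ and $\Theta$.

Note that $b(u)\leq\Theta^{u+2}$ and that $t(\cdot)$ is Lipschitz continuous, uniformly in $J$. Hence, if $r>r_*$, then $|B|\leq C|\xi|$ and $|B-B'|\leq C|\xi-\xi'|$. In proving $(i)$ and $(ii)$ we may thus assume $r\leq r_*$, so that $\rho\leq r_*$.

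\smallskip
$(i)$. Here $I=(-\infty,\tau(\xi)]$. Let $j\in J$ with $j\leq\tau(\xi)+3/4$. If $r_*^{1/8}\leq1/8$, then $I$ contains the interval $\{|u-j+1|\leq\rho^{1/8}\}$, on which $b=\Theta^j$ and $s\leq\rho$. Hence
\[
W_I\geq2\rho^{1/8}\Theta^j\rho^{-1}(2\rho)^{-3/4}\geq\Theta^j\rho^{-13/8}.
\]
If $t(\xi)\neq0$, there is such a $j$ with $|t(\xi)|\leq\Theta^{j+1}$. In any case, therefore,
\[|t(\xi)|\rho^{-3/2}\leq\Theta\rho^{1/8}W_I\leq c_1W_I\]
for small $r_*$. We conclude by~\eqref{dom}.

We record a consequence. If $t(\xi)\neq t(\xi')$, the lower bound in $(i)$ applies to $\xi$ or to $\xi'$. When $r<d$, this gives $|B|+|B'|\geq d^{-13/8}/8$. Thus
\begin{equation}\label{core}
|t(\xi)-t(\xi')|\,\big(1+|D^2\psi_d(z)|\big)\leq C\cR\qquad\text{if }r<d .
\end{equation}

\smallskip
$(ii)$. Now $S=B-B'$, the interval $I$ has endpoints $\tau(\xi)$ and $\tau(\xi')$, and $t=t(\xi)-t(\xi')$. If $r<d$, we apply~\eqref{dom} to $\pm A_I$ alone and use~\eqref{core} for the other term.

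Let $d\leq r\leq r_*$, so that $\rho=r$. By~\eqref{dom} we may assume
\begin{equation}\label{nondom}
c_1W_I<|t|r^{-3/2}.
\end{equation}
Then $|S|\leq C|t|r^{-3/2}$, and it suffices to prove $\mu(S)\geq|t|r^{-3/2}/8$. For $t>0$ this follows by testing on $e_\pm$. For $t<0$, set $c_2=16/c_1$. We claim that
\begin{equation}\label{front}
s(u)>c_2r\qquad\text{for all $u\in I$ with $b(u)>0$.}
\end{equation}
Granting this, Lemma~\ref{l:elem}-$(ii)$ gives $|A_I(e_0,e_0)|\leq2W_I/c_2\leq|t|r^{-3/2}/8$. Hence $S(e_0,e_0)\geq|t|r^{-3/2}/8$, as required.

To prove~\eqref{front}, observe that one of $|t(\xi)|$, $|t(\xi')|$ is at least $|t|/2$. So there is $j\in J$ such that $|t|\leq2\Theta^{j+1}$ and one endpoint of $I$ lies in $(j-\frac34,j+\frac34)$. Put $\ell=(c_2r)^{1/8}$; for small $r_*$ we have $\ell\leq1/16$. If~\eqref{front} fails, then $I$ comes within distance $\ell$ of a point $j'-1$ with $j'\in J$. If $j'\leq j$, then $I$ contains $[j-1+\ell,j-1+2\ell]$. If $j'>j$, then $j+2\in J$ and $I$ contains $[j+1-2\ell,j+1-\ell]$. On the interval so obtained, $b\geq\Theta^j$ and $s\leq2^8c_2r$. Therefore
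\[
W_I\geq\Theta^j\ell\,r^{-7/4}(1+2^8c_2)^{-3/4}\geq\frac{c_2^{1/8}}{2\Theta(1+2^8c_2)^{3/4}}\,|t|\,r^{-13/8}.
\]
For small $r_*$ this contradicts~\eqref{nondom}.

\smallskip
$(iii)$. We may assume $a\cdot(\xi'-\xi)>0$. In this case
\[B-B'=-\big(a\cdot(\xi'-\xi)\big)D^2\psi_d(z).\]
We use Lemma~\ref{l:elem}-$(iii)$ if $r\geq d$, and~\eqref{core} if $r<d$.
\end{Proofc}

We now choose the functions in Proposition~\ref{prop}. For $x\in\T^4$, let $e(x)=x/|x|$ if $0<|x|<1/4$, and let $e(x)$ be a fixed unit vector otherwise. Put $\xi_\infty(x)=r(x)^{-7/4}e(x)$ for $x\ne0$. Let $a_1,\dots,a_5$ be the vertices of a regular simplex inscribed in the unit sphere of $\R^4$. Then
\begin{equation}\label{simplex}
\max_l a_l\cdot\zeta\geq|\zeta|/4\qquad\forall\zeta\in\R^4 .
\end{equation}

We define integers $m_i$ and radii $d_i$ by induction, starting from $m_0=10$, $m_1=20$, $m_2=30$. At step $i\geq1$, set
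\[
J_i=\{j\in\N:\ m_{i-1}\leq j<m_{i+1},\ j\equiv i\ (\mathrm{mod}\ 2)\}.
\]
Let $t_{i,l}$ be the function $t$ associated with $J_i$ and $a_l$. The function $t_{i,l}\circ\xi_\infty$ vanishes near $0$ and for $|x|\geq1/8$, so it is smooth on $\T^4$. Choose $d_i\in(0,r_*]$ with
\begin{equation}\label{di}
d_i^{1/8}\Lip(t_{i,l}\circ\xi_\infty)\leq1,\qquad l=1,\dots,5 .
\end{equation}
Let $\chi_{i,l}$ be the amplifier associated with $J_i$, $a_l$ and $d_i$. By~\eqref{chi},
\begin{equation}\label{range}
\begin{aligned}
&\chi_{i,l}(\xi,\cdot)=0&&\text{for }\tau(\xi)\leq m_{i-1}-2,\\
&\chi_{i,l}(\xi,\cdot)\text{ is independent of $\xi$}&&\text{for }\tau(\xi)\geq m_{i+1}.
\end{aligned}
\end{equation}
We finish step $i$ by choosing $m_{i+2}\geq m_{i+1}+10$ so large that
\begin{equation}\label{mi}
\sum_{i'\leq i}\ \sup_{l,\xi,z}|D_z^2\chi_{i',l}(\xi,z)|\leq\Theta^{m_{i+2}-2}.
\end{equation}
Every integer $j\geq m_1$ belongs to some $J_i$, because $m_i\leq j<m_{i+1}$ implies $j\in J_i\cup J_{i+1}$.

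Define $\delta_k$ by $\delta_k^{-7/4}=\Theta^{m_{k+1}}$, let $\delta_\infty=0$, and set
\begin{gather*}
v_k^\pm=\varphi_{0,\delta_k}\mp\psi_{\delta_k},\qquad
w_{i,l}(x,z)=\chi_{i,l}(\xi_\infty(x),z),\\
\xi_k(x)=(r(x)\vee\delta_k)^{-7/4}e(x).
\end{gather*}
By~\eqref{range}, $w_{i,l}$ vanishes for $|x|\geq1/8$ and is independent of $x$ near $0$, so it extends smoothly to $\T^4\times\T^4$. Thus Proposition~\ref{prop}-$(i)$ holds. For $i\leq k$, neither $w_{i,l}$ nor $t_{i,l}\circ\xi_\infty$ changes if $\xi_\infty$ is replaced by $\xi_k$. Whenever $k=\infty$, it is understood that $x\neq0$.

\begin{Lemma}\label{l:key}
Let $k,k'\in\N\cup\{\infty\}$ and $x,x'\in\T^4$, and let $\bz$ be a phase.
\begin{itemize}
\item[(i)] Let $N$ be either of the matrices $N_k^\pm(x,\bz)$. Then $|N|\leq C(1+\mu(\pm N))$. Moreover, $|\xi_k(x)|$ and each summand in~\eqref{N} are bounded by $C(1+|N|)$.
\item[(ii)] Assume $k\neq k'$ and $\max_l|z_{h+1,l}|\leq r_*$, where $h=k\wedge k'$. Let $N=N_k^+(x,\bz)$ and $N'=N_{k'}^-(x',\bz)$. Then $1+|N-N'|\leq CE$, where
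\[
E:=\mu(N-N')+|x-x'|(1+|N|+|N'|).
\]
\end{itemize}
\end{Lemma}

\begin{Proofc}{Proof of Lemma~\ref{l:key}}
$(i)$. Let $R=|\xi_k(x)|$. By~\eqref{macro}, $R\leq C(1+\mu(\pm N))$, and block $0$ has norm at most $C_0R$. In block $(g,l)$, let $i$ be the largest index with a nonzero summand, if any. By~\eqref{range} and~\eqref{mi}, the norms of the other summands add up to at most $\Theta^{m_{i-1}-2}\leq R$. This gives the bound on the summands. Applying Lemma~\ref{l:amp}-$(i)$ to the summand of index $i$, we see that the block has norm at most $C(\mu(\pm N)+R)$.

\smallskip
$(ii)$. Put $\xi=\xi_k(x)$, $\xi'=\xi_{k'}(x')$, $\tau=\tau(\xi)$, $\tau'=\tau(\xi')$ and $R=|\xi|\vee|\xi'|\geq1$. Note that $\tau\wedge\tau'\leq m_{h+1}$. Let $\Delta_0$ be block $0$ of $N-N'$. Let $\Delta_{i,l}$ be the difference of the summands of index $(i,l)$, a missing summand being counted as zero.

For $i\leq h$ both summands are present. By~\eqref{di} and point $(i)$, the corresponding quantity $\cR$ of Lemma~\ref{l:amp} is at most $CE$. For $i>h$ at most one summand is present. Thus Lemma~\ref{l:amp} gives
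\begin{align}
|\Delta_{i,l}|&\leq C(\mu(\Delta_{i,l})+|\xi-\xi'|+E)&&\text{for }i\leq h,\label{low}\\
|\Delta_{i,l}|&\leq C\mu(\Delta_{i,l})&&\text{for }i=h+1,\label{mid}\\
|\Delta_{i,l}|&\leq C(\mu(\Delta_{i,l})+R)&&\text{for }i>h+1.\label{high}
\end{align}

In a given block, let $i$ be the largest index with $\Delta_{i,l}\neq0$. Then $\tau\vee\tau'>m_{i-1}-2$. By~\eqref{mi}, the other terms of that block have total norm at most $2R$, whence $\mu(\Delta_{i,l})\leq E+2R$. Together with~\eqref{low}--\eqref{high}, this yields
\begin{equation}\label{rough}
1+|N-N'|\leq C(E+R).
\end{equation}
If $|\tau-\tau'|\leq1/4$, these other terms vanish. Indeed, they can only occur for $i\geq4$, and then $m_{h+1}\geq\tau\wedge\tau'\geq m_{i-2}$. Their indices are therefore at most $i-3\leq h$, and the two summands cancel by~\eqref{range}. Each nonzero $\Delta_{i,l}$ is then a whole block of $N-N'$, so that
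\begin{equation}\label{single}
\mu(\Delta_{i,l})\leq E\quad\text{for all }i,l,\qquad\text{if }|\tau-\tau'|\leq1/4 .
\end{equation}
Finally, if $r(x)>\delta_k$ and $r(x')>\delta_{k'}$, then
\begin{equation}\label{D0}
\Delta_0=-2D^2\psi_0(x)+D^2v_\infty^-(x)-D^2v_\infty^-(x').
\end{equation}

Set $R_0=\Theta^{m_1+1}$. We distinguish four cases. In the first three we prove $R\leq CE$, which is enough by~\eqref{rough}.

\smallskip
{\it Case 1: $R\leq R_0$.} Both points lie in the compact set $\{r\geq R_0^{-4/7}\}$, where~\eqref{D0} holds and $D^2v_\infty^-$ is Lipschitz continuous. By Lemma~\ref{l:elem}-$(iii)$, $\mu(\Delta_0)\geq c-C|x-x'|$. Hence $R\leq R_0\leq CE$.

\smallskip
{\it Case 2: $R>R_0$ and $|\tau-\tau'|>1/4$.} By~\eqref{macro} and the choice of $\Theta$,
\[
E\geq\mu(\Delta_0)\geq R/8-C_0-C_0\Theta^{-1/4}R= R/16-C_0\geq R/32 .
\]

In the remaining cases $R>R_0$ and $|\tau-\tau'|\leq1/4$. Choose an integer $j$ within $5/8$ of both $\tau$ and $\tau'$. Then $m_1\leq j\leq m_{h+1}$.

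\smallskip
{\it Case 3: $j\geq\min J_{h+1}$.} One of $j-1$ and $j$ belongs to $J_{h+1}$. Exactly one summand of index $(h+1,1)$ is present, and $|z_{h+1,1}|\leq r_*$. By~\eqref{single} and Lemma~\ref{l:amp}-$(i)$,
\[E\geq\mu(\Delta_{h+1,1})\geq\Theta^{j-1}/8\geq cR.\]

{\it Case 4: $j<\min J_{h+1}$.} Then $j\in J_i$ for some $i\leq h$. By~\eqref{simplex}, Lemma~\ref{l:amp}-$(iii)$ and~\eqref{single},
\begin{equation}\label{detect}
|\xi-\xi'|\leq CE .
\end{equation}
Moreover, $j\leq m_h$, so $\tau\vee\tau'<m_{h+1}-2$. Hence all terms of index larger than $h+1$ vanish, and~\eqref{D0} holds. By~\eqref{low}, \eqref{mid}, \eqref{single} and~\eqref{detect}, every block $(g,l)$ of $N-N'$ has norm at most $CE$.

It remains to estimate $1+|\Delta_0|$. Here $x=\xi|\xi|^{-11/7}$, and likewise for $x'$. The differential of this map has norm at most $C|x|^{11/4}$, while $|D^3v_\infty^-(x)|\leq C|x|^{-11/4}$. Thus $D^2v_\infty^-$, as a function of $\xi$ outside a fixed ball, has bounded derivative and is Lipschitz continuous. By~\eqref{D0} and~\eqref{detect},
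\[
|\Delta_0+2D^2\psi_0(x)|\leq CE .
\]
Since $\mu(\Delta_0)\leq E$, Lemma~\ref{l:elem}-$(iii)$ gives $r(x)^{-3/2}\leq CE$. By Lemma~\ref{l:elem}-$(i)$ we conclude that $1+|\Delta_0|\leq CE$.
\end{Proofc}

\begin{Proofc}{Proof of Proposition~\ref{prop}}
Point $(i)$ has already been checked. For a large constant $\Lambda$, introduce the Pucci operator $\cP(X)=\max\{\tr(AX):I\leq A\leq\Lambda I\}$. It satisfies
\begin{equation}\label{pucci}
\cP(X)\geq(\Lambda-1)\mu(X)-n|X|,\qquad|\cP(X)-\cP(Y)|\leq n\Lambda|X-Y| .
\end{equation}
Set $\pi_\infty=0$ and, for $k\in\N$,
\[
\pi_k(\bz)=1\wedge\Big(\frac2{r_*}\max_l|z_{k+1,l}|-1\Big)^+ .
\]
We define
\begin{equation}\label{F}
F(x,\bz,X)=\inf_{k',x'}\Big\{\cP(X-N')+\Lambda\big(|x-x'|+\pi_{k'}(\bz)\big)(1+|N'|)\Big\},
\end{equation}
where $k'$ is odd or infinite, $x'\in\T^4$, and $N'=N^-_{k'}(x',\bz)$.

\smallskip
$(ii)$. By Lemma~\ref{l:key}-$(i)$ and~\eqref{pucci}, for $\Lambda$ large we have
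\begin{equation}\label{coer}
\cP(X-N')\geq|N'|-\Lambda-n\Lambda|X| .
\end{equation}
The choice $k'=\infty$, $x'=(\frac12,\frac12,\frac12,\frac12)$ gives $F\leq C(1+|X|)$. Hence $|F|\leq C(1+|X|)$. The ellipticity bounds are inherited from $\cP$.

\smallskip
$(iii)$. By~\eqref{coer}, every pair $(k',x')$ whose value is within $1$ of the infimum has $|N'|\leq C(1+|X|)$. When $\bz$ is replaced by $\tilde\bz$, both $N'$ and $\pi_{k'}$ change by at most $C\sum\Gamma_i|z_{i,l}-\tilde z_{i,l}|$. Since $|x-x'|+\pi_{k'}\leq2$, the Lipschitz estimate follows by using the same pairs at $(\tilde x,\tilde\bz)$.

Now let $X$ range in a bounded set. By Lemma~\ref{l:key}-$(i)$, there is $k_0$ such that the infimum may be restricted to the pairs with $\tau(\xi_{k'}(x'))\leq m_{k_0}-2$. For these pairs, the summands of index $i>k_0$ vanish. If $k'\geq k_0$, we also have $N'=N^-_\infty(x',\bz)$, so the pair $(\infty,x')$ does at least as well as $(k',x')$. Hence $F$ depends only on the $z_{i,l}$ with $i\leq k_0$.

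\smallskip
$(iv)$. For $k$ odd or infinite, the choice $(k',x')=(k,x)$ in~\eqref{F} gives the inequality for $N_k^-$.

Let $k$ be even, with $\pi_k(\bz)=0$, and let $N=N_k^+(x,\bz)$. Fix a pair $(k',x')$ as in~\eqref{F} and put $D=|x-x'|+\pi_{k'}(\bz)$. We claim that, with $C_1$ independent of $\Lambda$,
\begin{equation}\label{claim}
1+|N-N'|\leq C_1\big(\mu(N-N')+D(1+|N'|)\big).
\end{equation}
By Lemma~\ref{l:key}-$(i)$,
\begin{equation}\label{NN}
|N|\leq C(1+\mu(N-N')+|N'|).
\end{equation}
This proves~\eqref{claim} if $D\geq1$. If $D<1$, then both $\pi_k(\bz)$ and $\pi_{k'}(\bz)$ are less than $1$, and $k\neq k'$. So Lemma~\ref{l:key}-$(ii)$ applies, and~\eqref{claim} follows on inserting~\eqref{NN} in the definition of $E$.

We require $\Lambda\geq1+nC_1$. By~\eqref{pucci} and~\eqref{claim},
\[
\cP(N-N')+\Lambda D(1+|N'|)\geq n(1+|N-N'|)-n|N-N'|\geq1 .
\]
Thus $F(x,\bz,N)\geq1$.

Finally, let $x\neq0$ and $N=N_\infty^+(x,\bz)$. For large even $k$ we have $N=N_k^+(x,\bz)$, and neither $N$ nor $F(x,\cdot,N)$ depends on the points $z_{k+1,l}$. We may set these points equal to $0$ and apply the previous case.
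\end{Proofc}

\section{A counterexample for the homogenization problem}\label{sect:hom}

We turn to problem~\eqref{hom}. Let $\Omega$ be a probability space with a measurable, measure preserving action $(T_y)_{y\in\R^n}$. The assumptions on the operator are:
\begin{itemize}
\item[(H1)] the action is ergodic, and $H(x,y+y',X,\omega)=H(x,y,X,T_{y'}\omega)$;
\item[(H2)] $\nu\tr Y\leq H(x,y,X,\omega)-H(x,y,X+Y,\omega)\leq\nu^{-1}\tr Y$ whenever $Y\geq0$;
\item[(H3)] $|H(x,y,0,\omega)|\leq K$ and
\[
|H(x,y,X,\omega)-H(x',y',X,\omega)|\leq L(1+|X|)(|x-x'|+|y-y'|).
\]
\end{itemize}
The constants $\nu>0$, $K$ and $L$ are deterministic. By the theory of Ishii and Lions~\cite{IL}, problem~\eqref{hom} has exactly one bounded viscosity solution $u^\e$ for each $\e$ and $\omega$, and $|u^\e|\leq K$.

Our main result is the following.

\begin{Theorem}\label{thm:hom}
Let $n\geq64$. There is an operator $H$, satisfying (H1)--(H3) and $\Z^n$-periodic in $x$, such that for almost every $\omega$ and every nonempty compact set $Q\subset\R^n$
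\begin{equation}\label{fail}
\limsup_{\e\to0^+}\ \min_Qu^\e(\cdot,\omega)\geq1,\qquad
\liminf_{\e\to0^+}\ \max_Qu^\e(\cdot,\omega)\leq-1 .
\end{equation}
The medium can be chosen of either of the following kinds.
\begin{itemize}
\item[(a)] The action is mixing and, for every $R$, the restriction of $H$ to $\{|X|\leq R\}$ has a finite range of dependence in $y$.
\item[(b)] $\Omega=\T^n\times\T^n$, $T_y\omega=\omega+(y,\sqrt2y)$, and $H$ is locally Lipschitz continuous in all its arguments, including $\omega$. In this case~\eqref{fail} also holds for $\omega=0$.
\end{itemize}
\end{Theorem}

We obtain $H$ from Proposition~\ref{prop} by letting the phase depend on $y$. The next Lemma provides the phases. The constants $\Gamma_i$ and $r_*$ are those of the Proposition, and we omit $\omega$ from the notation.

\begin{Lemma}\label{l:med}
Let $\gamma>0$. There exist an ergodic action, numbers $\alpha_i>0$ and stationary continuous fields $Z_i:\R^n\to\T^n$ and $\eta_i,g_i:\R^n\to[0,1]$, $i\in\N$, with the following properties, where
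\[
\e_k:=\Big(k\sum_{i\leq k}\Gamma_i/\alpha_i\Big)^{-1}.
\]
\begin{itemize}
\item[(i)] $\Lip(Z_i)\leq2^{-i}/\Gamma_i$ and $\Lip(Z_{k+1})\leq r_*\e_k/(4k)$.
\item[(ii)] $\eta_i$ is smooth, and $|D^j\eta_i|\leq C\alpha_i^j$ for $j=1,2$. Near the support of $\eta_i$ we have $DZ_i=\alpha_iI$. Moreover, $\eta_i=1$ on $\{g_i<1\}$, and $\|g_i(0)\|_{L^n(\Omega)}\leq2^{-i}\gamma/\Gamma_i$.
\item[(iii)] Almost surely, $|Z_{k+1}(0)|\leq r_*/4$ for infinitely many even $k$ and infinitely many odd $k$.
\end{itemize}
One may take the action mixing, and the $Z_i$ independent, each with a finite range of dependence. Alternatively, one may take the action of Theorem~\ref{thm:hom}-(b), with $Z_i$ smooth in $\omega$ and with $(iii)$ valid at $\omega=0$.
\end{Lemma}

\begin{Proofc}{Proof of Lemma~\ref{l:med}}
We choose the fields one after the other. Condition $(i)$ only asks that $\Lip(Z_i)$ be small in terms of the previous choices.

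\smallskip
{\it The quasi-periodic medium.} For $\omega=(\omega',\omega'')$, let $\eta_i=1$, $g_i=0$ and
\[
Z_i(y)=p_i(\omega'+y)+q_i(\omega''+\sqrt2y),\qquad\alpha_i=p_i+q_i\sqrt2 .
\]
We choose the integers $p_i$, $q_i$ so that $\alpha_i$ is positive and as small as needed. Once $\alpha_i$ is small enough, $(p_i,q_i)$ is not proportional to any earlier pair. An integer matrix with nonzero determinant preserves the Lebesgue measure on the torus. Hence the variables $Z_i(0)$ are uniformly distributed and pairwise independent. The second Borel--Cantelli lemma, which holds for pairwise independent events, gives $(iii)$. At $\omega=0$ all the $Z_i(0)$ vanish.

\smallskip
{\it The mixing medium.} Take a Poisson process of intensity $\lambda$ in $\R^n$. Give its points $p$ independent marks $\zeta_p$, uniformly distributed in $[0,1]^n$. Let $V_p$ be the open Voronoi cell of $p$ intersected with the ball $B(p,1/\lambda)$, and set
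\[
\sigma(y)=5\wedge\dist\Big(y,\R^n\setminus\bigcup_pV_p\Big).
\]
Define $Z(y)=(1\wedge\sigma(y))(y-p+\zeta_p)$ modulo $\Z^n$ for $y\in V_p$, and $Z=0$ outside the cells. Let $g=1\wedge(5-\sigma)$. Let $\eta$ be the convolution of the indicator function of $\{\sigma>3\}$ with a fixed mollifier supported in the unit ball.

These fields are stationary, and their values at $y$ depend only on the marked points in $B(y,6+1/\lambda)$. We have $\Lip(Z)\leq C(1+1/\lambda)$, and $DZ=I$ on $\{\sigma>1\}$. The function $\eta$ is supported in $\{\sigma\geq2\}$ and equals $1$ on $\{\sigma>4\}=\{g<1\}$. Its first two derivatives are bounded by $C$. By scaling, the probability that $\sigma(0)=5$ tends to $1$ as $\lambda\to0$. Conditionally on this event, $g(0)=0$ and $Z(0)$ is uniformly distributed.

For each $i$ we take an independent copy of this construction. We choose its intensity so small that $\|g(0)\|_{L^n(\Omega)}\leq2^{-i}\gamma/\Gamma_i$ and that $\sigma(0)=5$ with probability at least $1/2$. Then we put $(Z_i,\eta_i,g_i)(y)=(Z,\eta,g)(\alpha_iy)$, with $\alpha_i$ small enough for $(i)$. The resulting action is a product of mixing actions, hence mixing. The events in $(iii)$ are independent and their probabilities are bounded below, so the Borel--Cantelli lemma applies again.
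\end{Proofc}

\begin{Proofc}{Proof of Theorem~\ref{thm:hom}}
We apply Lemma~\ref{l:med} with a small $\gamma$ to be chosen at the end; no constant below depends on $\gamma$. Let $z_{i,l}(y)$ be the block $Z_i(y)^{i,l}\in\T^4$, and define
\[
H(x,y,X,\omega)=8-16F(x^0,\bz(y),X).
\]
Proposition~\ref{prop}-$(ii)$ and -$(iii)$, together with Lemma~\ref{l:med}-$(i)$, give (H1)--(H3). They also give (a) or (b), since only finitely many $Z_i$ are involved when $X$ stays bounded.

\smallskip
{\it Step 1: approximate subsolutions.} Let $k$ be even, with $|Z_{k+1}(0)|\leq r_*/4$, and let $\e=\e_k$. By Lemma~\ref{l:med}-$(i)$,
\begin{equation}\label{frozen}
|Z_{k+1}(x/\e)|\leq r_*/2\qquad\text{for }|x|\leq k .
\end{equation}
Consider the smooth function
\[
V(x)=v_k^+(x^0)+\sum_{i\leq k}\sum_{l=1}^5\Big(\frac\e{\alpha_i}\Big)^2\eta_i\Big(\frac x\e\Big)\,w_{i,l}\Big(x^0,z_{i,l}\Big(\frac x\e\Big)\Big).
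\]
Note that $\sum_{i\leq k}\Gamma_i\e/\alpha_i=1/k$. In particular, $|V|\leq2+C/k$.

By Lemma~\ref{l:med}-$(ii)$, the Hessian of the term of index $(i,l)$ is everywhere bounded by $C\Gamma_i$. Where $g_i(x/\e)<1$, it differs from the corresponding summand in~\eqref{N} by at most $C\Gamma_i\e/\alpha_i$. With $G_k=\sum_{i\leq k}\Gamma_ig_i$, we get
\[
\big|D^2V(x)-N_k^+(x^0,\bz(x/\e))\big|\leq C/k+CG_k(x/\e).
\]
By~\eqref{frozen} and Proposition~\ref{prop}-$(iv)$,
\begin{equation}\label{sub}
H(x,x/\e,D^2V,\omega)\leq-8+C/k+CG_k(x/\e)\qquad\text{for }|x|\leq k .
\end{equation}

{\it Step 2: comparison.} Fix $R_1$ with $R_1^2=32n\Lambda(K+7)$. For $\hat x\in Q$, let $\hat B=B(\hat x,R_1)$ and
\[
W(x)=V(x)+4-(K+7)\frac{|x-\hat x|^2}{R_1^2}.
\]
The quadratic term changes the left hand side of~\eqref{sub} by at most $1$, and $W\leq6+C/k$. Hence, for $k$ large in terms of $Q$,
\[
W+H(x,x/\e,D^2W,\omega)\leq CG_k(x/\e)\ \text{ in }\hat B,\qquad W\leq-K\leq u^\e\ \text{ on }\partial\hat B .
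\]
Since $W$ is smooth and $u^\e$ is a supersolution, the function $w=(W-u^\e)^+$ satisfies $\cP(D^2w)\geq-CG_k(x/\e)$ in $\hat B$ in the viscosity sense, and it vanishes on $\partial\hat B$. The Alexandrov--Bakelman--Pucci estimate~\cite[Chapter 3]{CC} gives $\sup_{\hat B}w\leq C\|G_k(\cdot/\e)\|_{L^n(\hat B)}$. With $G=\sum_{i\in\N}\Gamma_ig_i\geq G_k$, we obtain
\begin{equation}\label{last}
u^{\e_k}(\hat x)\geq2-C/k-C\|G(\cdot/\e_k)\|_{L^n(B(\hat x,R_1))}\qquad\forall\hat x\in Q.
\end{equation}

{\it Step 3: conclusion.} The field $G$ is stationary and $\|G(0)\|_{L^n(\Omega)}\leq\gamma$. By the ergodic theorem (see~\cite[Section 7.1]{JKO}), almost surely the average of $G(\cdot/\e)^n$ over any fixed ball converges to the expectation of $G(0)^n$. There are finitely many balls of radius $R_1+1$ such that each $B(\hat x,R_1)$, $\hat x\in Q$, lies in one of them. So the upper limit of the last term in~\eqref{last} is at most $C\gamma$, uniformly on $Q$. We choose $\gamma$ with $C\gamma\leq1$. In case (b), $G=0$ for every $\omega$ and this step is not needed.

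Letting $k\to\infty$ along the even integers given by Lemma~\ref{l:med}-$(iii)$, we obtain the first inequality in~\eqref{fail}.

For the second one, take $k$ odd and replace $v_k^+$ by $v_k^-$ in the definition of $V$. Proposition~\ref{prop}-$(iv)$ now gives
\[H(x,x/\e,D^2V,\omega)\geq8-C/k-CG_k(x/\e)\qquad\text{for }|x|\leq k.\]
Steps 2 and 3 apply to $W=V-4+(K+7)|x-\hat x|^2/R_1^2$ and $w=(u^\e-W)^+$, and the proof is complete.
\end{Proofc}

\begin{Remc}{Example}
The same operator gives a counterexample for the Dirichlet problem without a zeroth order term:
\[
H\left(x,\frac x\e,D^2u^\e,\omega\right)=0\quad\text{in }B(0,R_1),\qquad u^\e=0\quad\text{on }\partial B(0,R_1).
\]
Indeed, take $\hat x=0$ in Step 2. For the large even $k$ considered there, $W\leq0$ on the boundary and $H(x,x/\e,D^2W,\omega)\leq CG_k(x/\e)$ inside, so~\eqref{last} still holds at $0$. The odd case is symmetric. Hence, almost surely,
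\[
\liminf_{\e\to0^+}u^\e(0)\leq-1,\qquad\limsup_{\e\to0^+}u^\e(0)\geq1 .
\]
\end{Remc}

\end{document}
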